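\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}

\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\wt}{\widetilde}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title{Parallelisable manifolds as smooth branched coverings of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper shows that every closed, connected, stably parallelisable $n$--manifold is a simple covering of the $n$--sphere branched along a smoothly embedded submanifold. This answers a question of Gromov. The covering is built from a symmetric representation of the fundamental group of a homology sphere, and the orbits of the representation are used to keep the branch set embedded. The result applies in particular to tori, compact Lie groups and exotic spheres.
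\end{abstract}


\section{Introduction}

Alexander~\cite{Al} represents every closed, orientable PL $n$--manifold as a covering of $S^n$ branched along the codimension--$2$ skeleton of a simplex. The branch set can be taken to be a link in dimension three (see Hilden~\cite{Hi} and Montesinos~\cite{Mo}), and an embedded surface in dimension four by work of Iori and Piergallini~\cite{IP}. Berstein and Edmonds~\cite{BE} give manifolds of dimension eight and higher for which singularities of the branch set cannot be avoided. Their obstruction, like those of Brand~\cite{Br}, comes from the tangent bundle, and Gromov~\cite{Gr} asks whether a parallelisable manifold always admits a covering with smooth branch set. To our knowledge, only special families were known in high dimensions, and these did not include the tori. We answer the question affirmatively.

\begin{theorem}\label{thm:main}
Let $M$ be a closed, connected, stably parallelisable smooth manifold of dimension $n\ge5.$ Then there is a simple branched covering $M\to S^n$ whose branch set is an orientable, smoothly embedded submanifold.
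\end{theorem}

Our construction has features in common with the method of symmetric representations of Joswig~\cite{Jo} and Rubinstein and Tillmann~\cite{RT}. One carries a set of labels across codimension--$1$ walls and records how it is permuted. The only local obstruction to obtaining a representation of the fundamental group lies in codimension two, and the orbits of the representation decide which submanifolds are embedded. In \cite{RT} the labels are the corners of a simplex, and the submanifolds are normal hypersurfaces. We use as labels a large number of points of $M.$ This is described in Section~\ref{sec:labels}, where the Barratt--Priddy--Quillen--Segal theorem and homological stability supply a representation with the orbits that we need.

In Section~\ref{sec:homology spheres}, a theorem of Hausmann and Vogel~\cite{HV} is used to realise this representation on a homology sphere, with no branching at all. We then exchange the homology sphere for $S^n,$ at the cost of branching along a knot. The outcome is a smooth branched covering whose total space agrees with $M$ below the middle dimension.

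Section~\ref{sec:middle} deals with the middle dimension. A surgery on the total space preserves smoothness of the branch set if it is performed on a submanifold that embeds in the base. In even dimensions this is arranged by replacing the surgery spheres with homology spheres, along which all labels but one are permuted transitively.


\section{Symmetric representations and slits}
\label{sec:labels}

The approach is introduced informally in \S\ref{subsec:examples}, and standard tools are collected in \S\ref{subsec:tools}. The basic operation on branched coverings is given in \S\ref{subsec:slits}, and the representation is constructed in \S\ref{subsec:labels}.

\subsection{Examples}
\label{subsec:examples}

Label the $d$ sheets of a branched covering of $S^n$ over a base point. Propagating the labels along paths that avoid the branch set $B$ gives the \emph{symmetric representation} $\pi_1(S^n\setminus B)\to\Sym(d),$ which determines the covering.

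\begin{example}[Corners as labels]
In a triangulation of $S^n,$ reflect the labels of the corners of an $n$--simplex across its facets. A circuit around an $(n-2)$--face transposes two labels if the face has odd degree, and is trivial otherwise. The resulting covering is branched along the odd faces; see Izmestiev and Joswig~\cite{IJ} and Witte~\cite{Wi}. Their union is usually singular. If there are no odd faces, then the covering is trivial for $n\ge2,$ because the sphere is simply connected. On a homology sphere, by contrast, labels can be permuted in a complicated way without any branching.
\end{example}

\begin{example}[Products of spheres]
Take two labels, and transpose them on crossing the hypersurface $S^j\times D^{n-j-1}\subset S^n,$ where $0\le j\le n-2.$ The branch set is the boundary of the hypersurface. The total space is $S^{j+1}\times S^{n-j-1},$ the result of surgery on $S^j\subset S^n.$
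\end{example}

\subsection{Branched coverings and framed manifolds}
\label{subsec:tools}

Manifolds are smooth, and corners are rounded without comment. A map $f\colon X\to S^n$ from a closed, connected manifold is a \emph{smooth branched covering} with \emph{branch set} $B$ if $B$ is a closed submanifold of codimension two, $f$ is a covering over $S^n\setminus B,$ and at each point over $B$ the map is either a local diffeomorphism or has the form $(z,y)\mapsto(z^2,y)$ in coordinates on $\mathbb{C}\times\mathbb{R}^{n-2}.$ It is \emph{simple} if each fibre contains at most one point of the second kind.

A \emph{framing} of a manifold is a stable trivialisation of its tangent bundle. We frame $S^n$ as the boundary of $D^{n+1},$ and $S^j\times D^{n-j}$ by its standard embedding in $S^n.$ An immersion of codimension zero is \emph{framed} if it preserves the framings up to homotopy. Thus an embedding of $S^j\times D^{n-j}$ is framed if and only if the framing of the target extends over the trace of the surgery on it. We use the following standard facts.

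\begin{itemize}
\item[(T1)] (Immersions \cite{Hir}.) Let $U$ and $Z$ be framed $n$--manifolds, where $U$ is compact with handles of index at most $n-2.$ Every map $U\to Z$ is homotopic to a framed immersion, and homotopic framed immersions are regularly homotopic. In the relative form of the first statement, the immersion and the homotopy between the framings are prescribed on part of $U.$

\item[(T2)] (Thickenings \cite[Chapter 1]{Wa}.) Let $Z$ be a closed, connected, framed $n$--manifold, and let $L$ be obtained from $Z$ by attaching finitely many cells of dimensions $1,\ldots,j,$ where $2j\le n+1.$ Then $L$ is homotopy equivalent, relative to $Z,$ to a framed cobordism on $Z$ with handles of index at most $j.$ The inclusion of the other end is $(n-j)$--connected.

\item[(T3)] (Acyclic complexes.) Write each generator $g_i$ of a finitely generated perfect group as a product $w_i$ of commutators. The complex of the presentation $\langle g_i\mid g_iw_i^{-1}\rangle$ is a finite acyclic $2$--complex, and its fundamental group maps onto the given group. By obstruction theory, a map from an acyclic complex is null-homotopic if it is trivial on $\pi_1,$ and an oriented acyclic manifold has a unique framing.
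\end{itemize}

For the remainder of the paper, $M$ is a closed, connected, framed manifold of dimension $n\ge5,$ and
$$\pi=\pi_1(M),\qquad k=\lfloor n/2\rfloor,\qquad m=\lfloor (n-1)/2\rfloor.$$
Note that $2\le m\le k\le n-3.$

\subsection{Slits}
\label{subsec:slits}

Let $f\colon X\to S^n$ be a smooth branched covering with branch set $B.$ A \emph{slit} is a compact, connected hypersurface $V\subset X$ with non-empty boundary, together with a product neighbourhood $U=V\times[-1,1]$ that is embedded by $f$ in $S^n\setminus B.$ We introduce a new label, and transpose it with the label of the sheet containing $V$ on crossing $f(V).$ In other words, cut $X$ along $V,$ cut a \emph{new sheet} $S^n$ along $f(V),$ and glue the sides crosswise. Denote the result by $X_V.$

\begin{lemma}[Slitting]\label{lem:slit}
The manifold $X_V$ is a smooth branched covering of $S^n$ with branch set $B\sqcup f(\partial V).$ It is the upper end of the cobordism
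$$T_V=(X\times[0,1])\cup D^{n+1},$$
in which $(v,s)\in U\subset X\times\{1\}$ is identified with $f(v,-s)\in\partial D^{n+1}.$ If $V=S^j\times D^{n-j-1}$ and $f|_U$ is isotopic to the standard embedding, then $T_V$ is the trace of the surgery on $U.$
\end{lemma}

\begin{proof}
The maps to $S^n$ fit together to a local diffeomorphism along the interior of $V.$ Transverse to $\partial V,$ the construction is the usual one for the Riemann surface of the square root. Cutting along $V$ gives the same manifold as removing the interior of $U,$ and the crosswise gluing is then the reflection of $\partial U.$ This proves the first two claims. In the last, $D^{n+1}$ is a handle $D^{j+1}\times D^{n-j}$ with attaching region $f(U),$ and the reflection extends over it.
\end{proof}

We call $T_V$ the \emph{trace} of the slit. Slits with disjoint images can be used simultaneously, with one new sheet for each.

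\subsection{Symmetric representations with labels in a manifold}
\label{subsec:labels}

The space $\cC_d=E\Sym(d)\times_{\Sym(d)}M^d$ classifies $d$--fold coverings whose total space is equipped with a map to $M.$ Its fundamental group is $\pi\wr\Sym(d).$ The tautological covering of $\cC_d$ is homotopy equivalent to $M\times\cC_{d-1},$ and its map to $M$ is the projection.

Let $\cQ$ be a component of $\Omega^\infty\Sigma^\infty(M_+),$ so that $\pi_i(\cQ)$ is the finitely generated framed bordism group $\Omega_i^{\rm fr}(M).$ The Pontryagin--Thom construction gives maps $\beta_d\colon\cC_d\to\cQ,$ compatible with the addition of a point. We need two of their properties.

\begin{itemize}
\item[(Q1)] If $Z$ is a closed, framed $n$--manifold and $Z\to\cC_d\to\cQ$ is framed bordant to a map $S^n\to\cQ$ representing $\alpha,$ then the covering of $Z$ with its map to $M$ represents $\alpha\in\Omega^{\rm fr}_n(M).$ This expresses that $\beta_d$ is adjoint to the transfer \cite{KP}.

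\item[(Q2)] Given $j,$ the homotopy fibre of $\beta_d$ has trivial reduced homology in degrees at most $j$ for all large $d.$ Indeed, $\cC_\infty\to\cQ$ is a homology equivalence \cite{BP,Se} for all local coefficients on $\cQ$ \cite{RW}, and labelled configuration spaces satisfy homological stability for these abelian coefficient systems \cite{Kra}.
\end{itemize}

Let $Y_d$ be the homotopy fibre of the map from $\cC_d$ to the Postnikov section of $\cQ$ that retains the homotopy groups of degree less than $n.$ Fix a large $d,$ and write $Y=Y_d$ and $G=\pi_1(Y).$ The map $Y\to\cC_d$ gives a $d$--fold covering $\wt Y\to Y$ and a map $\psi\colon\wt Y\to M.$

\begin{proposition}[The representation and its orbits]\label{pro:Y}
If $d$ is sufficiently large, then $Y$ and $\wt Y$ are connected and the following hold.
\begin{enumerate}
\item $H_i(Y)=0$ for $0<i<n,$ and $H_n(Y)=\pi_n(\cQ).$
\item $Y$ is homotopy equivalent to a complex with finite $n$--skeleton.
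\item The map $\psi$ is surjective on $\pi_1,$ with finitely generated perfect kernel $K,$ and $H_i(M,\wt Y;\Z\pi)=0$ for $i\le n.$
\item The complement of $\pi_1(\wt Y)$ in $G$ is a single double coset $KgK.$
\end{enumerate}
\end{proposition}

\begin{proof}
The map from $Y$ to the $(n-1)$--connected cover of $\cQ$ has the same homotopy fibre as $\beta_d.$ So (Q2) implies that $Y$ is connected and satisfies (1).

For (2), we use an argument in the spirit of the examples of Stallings and Bieri \cite{Bi}. Choose embedded loops $\ell_1,\ldots,\ell_b$ forming a basis of $H_1(M)/\text{torsion}=\Z^b.$ Summing over the coordinates defines a $\Z^b$--covering of $M^d.$ If $b>0,$ divide the coordinates into $b$ blocks, each of size greater than $n.$ Let $F\subset M^d$ consist of the points which have, for each $i,$ a coordinate of the $i$--th block on $\ell_i.$ A product of $s$ pairs $(M,\ell_i)$ is $(s-1)$--connected, so $F\to M^d$ is $n$--connected. Now $F$ is a finite union of products in which each $\ell_i$ occurs as a factor, and intersections of these have the same form. The preimage of such a product is an $\mathbb{R}^b$--bundle over a compact manifold. Hence the preimage of $F$ is homotopy finite, and the $\Z^b$--covering has finite $n$--skeleton up to homotopy. This is also clear if $b=0.$

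Having finite $n$--skeleton passes to finite coverings, and from the base and fibre of a fibration to its total space. The covering of $\cC_d$ associated with the commutator subgroup fibres over $B\Alt(d),$ with fibre a finite covering of the above $\Z^b$--covering. Since $\beta_d$ is an isomorphism on $H_1,$ the space $Y$ fibres in turn over this covering of $\cC_d.$ The fibre is a connected loop space with finitely generated homotopy groups, and so has finite skeleta. This proves (2).

The homotopy fibre of $\psi$ is $Y_{d-1}.$ Hence $\wt Y$ is connected, $K$ is the image of $\pi_1(Y_{d-1}),$ and (3) follows from (1) and (2) for $Y_{d-1}.$

The cosets in $G/K$ correspond to pairs consisting of a label and a lift of that label to the universal covering of $M.$ So $G/K=\{1,\ldots,d\}\times\pi,$ where $G$ acts through $\pi\wr\Sym(d)$ and $\pi_1(\wt Y)/K=\{1\}\times\pi.$ The image of $K$ is the commutator subgroup of $\pi\wr\Sym(d-1).$ It contains $\Alt(d-1)$ and all elements $(h,h^{-1},1,\ldots,1)\in\pi^{d-1},$ and is therefore transitive on $\{2,\ldots,d\}\times\pi.$ This is (4).
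\end{proof}


\section{Coverings of homology spheres}
\label{sec:homology spheres}

We first find an unbranched covering of a homology sphere that approximates $M.$ It is then converted into a smooth branched covering of $S^n,$ by changes that are confined to a neighbourhood of a $2$--dimensional set.

\subsection{An unbranched covering}

Hausmann and Vogel~\cite{HV} prove that if $\pi_1(Y)$ is finitely presented and perfect and $n\ge5,$ then every class in $\pi_n$ of the plus construction $Y^+$ is induced by a map from a homology $n$--sphere to $Y.$ By Kervaire~\cite{Ke2}, a homology sphere of this dimension can be taken to be smooth, is stably parallelisable, and bounds a contractible manifold after connected sum with a homotopy sphere.

\begin{lemma}\label{lem:Sigma}
There is an $m$--connected map $\Sigma\to Y,$ where $\Sigma$ is a homology $n$--sphere framed as the boundary of a contractible manifold $C,$ with the following property. If $p\colon\wt\Sigma\to\Sigma$ is the induced covering, then $\wt\Sigma\to M$ is framed bordant to the identity of $M.$
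\end{lemma}

\begin{proof}
By Proposition~\ref{pro:Y}, $\pi_n(Y^+)=H_n(Y)=\Omega^{\rm fr}_n(M).$ Choose a homology sphere $\Sigma\to Y$ representing the class $\alpha$ of the identity.

Attach finitely many cells of dimension at most $m$ to $\Sigma$ to obtain an $m$--connected map $L\to Y.$ Then $H_*(L,\Sigma)$ is concentrated in degree $m,$ where it is free and equal to $H_m(L).$ The Hurewicz map $\pi_{m+1}(Y,L)\to H_{m+1}(Y,L)=H_m(L)$ is onto. We can therefore attach $(m+1)$--cells over $Y$ so that $H_*(L,\Sigma)=0.$ Apply (T2), and replace $\Sigma$ by the other end of the cobordism. This is a homology sphere representing $\alpha,$ and its map to $Y$ is $m$--connected since $n-m-1\ge m.$

After connected sum with a homotopy sphere, $\Sigma=\partial C$ with $C$ contractible. The complement of a ball in $C$ is a framed cobordism to $S^n,$ and is a plus construction on $\Sigma.$ So the map from $\Sigma$ to the $(n-1)$--connected cover of $\cQ$ extends over it, and (Q1) applies.
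\end{proof}

\subsection{Passing to the standard sphere}

We realise a knot group by surgery, as in Kervaire~\cite{Ke1}. In this group $G$ commutes with its conjugate by a meridian, so killing the meridian also kills the perfect group $G.$ The commutation relations must be imposed without changing homology.

\begin{lemma}\label{lem:J}
Let $A$ be an acyclic complex as in (T3), with fundamental group $\Gamma.$ There is a complex $J,$ obtained from $A\vee A$ by attaching finitely many $2$--cells and $3$--cells, such that $\pi_1(J)=\Gamma\times\Gamma$ and $H_*(J,A\vee A)=0$ for all coefficient modules on which one of the two factors acts trivially.
\end{lemma}

\begin{proof}
Relative to the base point, the chain complex of $A$ over $\Z\Gamma$ is a square matrix $\partial$ whose augmentation is the identity. The chain complex of $(A\times A,A\vee A)$ is its tensor square. So the boundaries in degree two are spanned by the images of $\partial\otimes1$ and $1\otimes\partial,$ and they include the image of
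$$u=\partial\otimes1+1\otimes\partial-\partial\otimes\partial.$$
Hence we can attach $3$--cells to the $2$--skeleton of $A\times A,$ along $\Z[\Gamma\times\Gamma]$--combinations of the attaching maps of the $3$--cells of $A\times A,$ so that the relative boundary map is $u.$ If either factor acts trivially, then $u$ becomes the identity.
\end{proof}

\begin{proposition}[First branched covering]\label{pro:X}
There are a smooth branched covering $f\colon X\to S^n$ with branch set $B,$ a framing of $X,$ a map $X\to M$ and an open set $\Omega\subset\Sigma$ with the following properties, where $\wt\Omega=p^{-1}(\Omega).$
\begin{enumerate}
\item There are framed embeddings $\Omega\subset S^n\setminus B$ and $\wt\Omega\subset X.$ On $\wt\Omega$ we have $f=p,$ and the two maps to $M$ agree.
\item The inclusion $\Omega\to\Sigma$ is $(n-3)$--connected, and $H_i(X,\wt\Omega;\Z\pi)=0$ for $i\le n-3.$
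\item The map $X\to M$ is an isomorphism on $\pi_1$ and is framed bordant to the identity.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $A$ as in (T3) and a map $\varphi\colon A\to\Sigma$ that is onto $\pi_1(\Sigma)=G.$ Let $t$ be the circle in $\Sigma\vee S^1.$ Attach $J$ to this wedge along $A\vee A,$ using $\varphi$ on the first copy of $A,$ and $\varphi$ with its base point dragged around $t$ on the second. Thicken the result to a cobordism on $\Sigma$ by (T2), and add a $2$--handle along $t.$ Call this cobordism $W,$ and its upper end $S.$

Up to homotopy, $W$ is $\Sigma\cup J$ with both copies of $A$ attached by $\varphi.$ Hence $H_*(W,\Sigma)=0$ and $\pi_1(W)=G/[G,G]=1.$ The handles have index at most three, so $S$ is also simply connected. By the $h$--cobordism theorem $W\cup C$ is a disc, and we identify $S$ with $S^n.$ Let $\Omega$ be the set of points of $\Sigma$ that reach $S$ under a gradient-like flow for the handles. Its complement is a finite union of submanifolds of dimension at most two, so $\Omega\to\Sigma$ is $(n-3)$--connected. The flow gives a framed embedding of $\Omega$ in $S,$ and these flow lines miss the cocore of the last handle.

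Take the double covering of $W$ branched along this cocore. Its lower boundary consists of two copies $\Sigma_0$ and $\Sigma_1$ of $\Sigma.$ Cap off $\Sigma_1$ with $C,$ and call the result $W'.$ Each of the two lifts of $J$ has one copy of $A$ attached to $\Sigma_0$ and the other to $\Sigma_1.$ Collapsing $C$ and the core of the last handle gives
$$W'\simeq\Sigma_0\cup_A(J/A)\cup_A(J/A),$$
where each quotient collapses the copy of $A$ that is attached to $\Sigma_1.$ By Lemma~\ref{lem:J}, the remaining copy of $A$ includes into $J/A$ by an isomorphism on $\pi_1$ and on homology with $\Z\Gamma$--coefficients. So $W'$ deformation retracts onto $\Sigma_0.$

It follows that the covering $\wt\Sigma\to\Sigma_0$ extends to a covering $\wt W'\to W',$ and that the framing and the map to $M$ extend over $\wt W'.$ The upper end $X_0$ of $\wt W'$ is a smooth branched covering of $S^n$ of degree $2d,$ whose branch set is a knotted $(n-2)$--sphere. The preimage of $\Omega$ in $X_0$ consists of $\wt\Omega$ and $d$ copies of $\Omega.$ By duality, $\wt W'$ is a $\Z\pi$--homology cobordism.

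Before the $d$ copies of $C$ are attached, $\wt W'$ has the same fundamental group as $X_0.$ Hence the kernel of $\pi_1(X_0)\to\pi$ is normally generated by $K\le\pi_1(\wt\Omega)$ and the fundamental groups of the $d$ copies of $\Omega.$ These $d+1$ groups are finitely generated and perfect. For each of them, choose an acyclic $2$--complex as in (T3) and a framed $(n-1)$--dimensional handlebody $V$ with this spine. By (T1) and general position, these handlebodies can be embedded as slits that carry the given groups and have disjoint images in $\Omega.$ Let $X$ be the result of slitting $X_0$ along them.

The framing and the map to $M$ extend over the trace by (T3), and the trace is a $\Z\pi$--homology cobordism. The spines have codimension at least three, so the new sheets are simply connected, and van Kampen's theorem gives $\pi_1(X)=\pi.$ Finally, remove from $\Omega$ closed regular neighbourhoods of the images of the slits. Then $\Omega\to\Sigma$ is still $(n-3)$--connected. We have constructed a framed $\Z\pi$--homology cobordism over $M$ from $\wt\Sigma$ to $X$ that contains $\wt\Omega\times[0,1],$ and all claims follow.
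\end{proof}

\subsection{The surgery kernel}

The map $\wt\Omega\to\wt Y$ is $m$--connected. The next lemma shows that the classes which remain to be killed can be found away from the branch set.

\begin{lemma}[Kernel is carried by the unbranched part]\label{lem:kernel}
Suppose $T'$ is obtained from $\wt\Omega$ by attaching a possibly empty set of $k$--cells, and that $\wt\Omega\to\wt Y$ extends to a $k$--connected map $T'\to\wt Y.$ Let $T=X\cup T'.$ Then $T\to M$ is $k$--connected, and the kernel of $\pi_k(T)\to\pi_k(M)$ is contained in the image of $\pi_k(T').$
\end{lemma}

\begin{proof}
Use coefficients in $\Z\pi.$ For $i\le k,$ we have $H_i(T,T')=0$ by Proposition~\ref{pro:X}, and $H_i(M,T')=0$ by Proposition~\ref{pro:Y}(3). Hence $H_i(M,T)=0$ for $i\le k,$ and both maps
$$H_{k+1}(\wt Y,T')\to H_{k+1}(M,T')\to H_{k+1}(M,T)$$
are onto. Since $\pi_1(T)=\pi,$ the Hurewicz theorem shows that $T\to M$ is $k$--connected and that the last group is $\pi_{k+1}(M,T).$ It also shows that $\pi_{k+1}(\wt Y,T')$ maps onto the first group. Now take boundaries.
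\end{proof}


\section{The middle dimension}
\label{sec:middle}

It remains to pass from $X$ to $M$ by slits. In odd dimensions the surgery spheres embed in the base by general position. In even dimensions their images have double points, and these are removed using Proposition~\ref{pro:Y}(4). We use Wall's intersection and self-intersection numbers \cite[Chapter 5]{Wa}.

\subsection{Odd dimensions}

\begin{proposition}\label{pro:odd}
If $n=2k+1,$ then $M$ is obtained from $X$ by slitting.
\end{proposition}

\begin{proof}
Here $m=k,$ so Lemma~\ref{lem:kernel} applies with $T=X.$ Let $W$ be a framed cobordism over $M$ from $X$ to $M.$ After surgery in its interior, $W\to M$ is $(k+1)$--connected, and the inclusions of both ends are then $k$--connected. So $H_*(W,X;\Z\pi)$ is concentrated in degree $k+1,$ where it is finitely generated and stably free \cite[Lemma 2.3]{Wa}. After connected sums with $S^{k+1}\times S^{k+1},$ it has a basis with respect to which the torsion vanishes. Represent this basis by discs with boundary in $X,$ and make them disjoint and embedded by piping their double points across the boundary. Their neighbourhoods are handles, and the rest of $W$ is an $s$--cobordism. Thus $M$ is the result of surgery on a link of framed embeddings $S^k\times D^{k+1}\to X,$ each null-homotopic in $M.$

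Two regularly homotopic links of this kind are isotopic if the intersection and self-intersection numbers of the tracks of their cores vanish. Indeed, the Whitney trick then gives a concordance, and concordance implies isotopy in codimension at least three \cite{Hu}. Pushing a finger of one component along an arc and through a component changes the corresponding number by $\pm g,$ where $g$ is given by the arc and the sign can be chosen freely.

By Lemma~\ref{lem:kernel} and (T1), our link is regularly homotopic to a link in $\wt\Omega.$ Since $\pi_1(\wt\Omega)\to\pi$ is onto, finger moves in $\wt\Omega$ make all numbers vanish. So we may assume that the link lies in $\wt\Omega.$ By general position, we may also assume that $p$ embeds it in $\Omega.$

The image of each component is a framed embedding in $S^n,$ and hence is regularly homotopic to the standard one. The track has a self-intersection number in $\Z$ or $\Z_2.$ Push a finger of the component along an arc in $\wt\Omega$ and through a different lift of its own image. This is an isotopy of the link in $X,$ but it changes the number in $S^n$ by $\pm1.$ We can therefore arrange that the image of each component is isotopic to the standard embedding. Lemma~\ref{lem:slit} now realises the surgeries by slits.
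\end{proof}

\subsection{Even dimensions}

Suppose that $n=2k,$ so $k\ge3$ and $m=k-1.$ Two rounds of slits are needed. In the first, we apply the stable classification theorem of Kreck \cite[Theorem 2]{Kre} in the following form. If $X_1\to M$ is $k$--connected and framed bordant to the identity, then for some $r$ and $s$ there is a diffeomorphism
$$X_1\,\#\,s(S^k\times S^k)\cong M\,\#\,r(S^k\times S^k)$$
that is compatible with the framings and the maps to $M.$ Here each summand is framed as the boundary of $S^k\times D^{k+1}\subset\mathbb{R}^{n+1},$ and is mapped to a point.

The module $\pi_k(\wt Y,\wt\Omega)=\pi_k(\wt Y,\wt\Sigma)$ is finitely generated by Proposition~\ref{pro:Y}(2). Represent the boundaries of generators by framed embeddings $a_i\colon S^{k-1}\times D^{k+1}\to\wt\Omega.$ By (T1) and general position, the maps $pa_i$ are disjoint embeddings, each isotopic in $S^n$ to the standard one. Slitting along the hypersurfaces $V_i=a_i(S^{k-1}\times D^k)$ gives a smooth branched covering $f_1\colon X_1\to S^n.$ The trace $T$ consists of $k$--handles, and maps to $M$ by the chosen null-homotopies in $\wt Y.$ By Lemma~\ref{lem:kernel}, the maps from $T$ and $X_1$ to $M$ are $k$--connected.

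Call one side of each $V_i$ positive. Let $O\subset X_1$ be the open set formed by $\wt\Omega\setminus\bigcup V_i,$ the new sheets $S^n\setminus p(V_i),$ and the interiors of the positive sides, along which these are joined. Then $f_1$ is a local diffeomorphism on $O.$

\begin{lemma}\label{lem:stable}
After adding finitely many standard embeddings in small balls to the $a_i,$ the framing of $X$ can be extended over $T$ so that $f_1|_O$ is framed and $X_1\cong M\,\#\,r(S^k\times S^k),$ compatibly with the framings and the maps to $M.$
\end{lemma}

\begin{proof}
Take any extension. The map $f_1$ is framed on $\wt\Omega\setminus\bigcup V_i.$ It is also framed on each new sheet $D^k\times S^k,$ since this lies in the boundary of a disc $D^{n+1}\subset T.$ The only obstruction to its being framed on $O$ is therefore an element of $\pi_k(SO)$ on each core $D^k\times\{\ast\}.$ This is removed by changing the framing on the corresponding handle.

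If $a_i$ is standard in a small ball, then its handle adds a boundary connected summand $S^k\times D^{k+1}$ to $T.$ The core sphere can be taken in $O,$ with a tubular neighbourhood that $f_1$ maps to a standard $S^k\times D^k\subset S^n.$ So our choice gives this summand its standard framing, and Kreck's theorem completes the proof.
\end{proof}

Let $x_1,\ldots,x_r\colon S^k\times D^k\to X_1$ be the disjoint framed embeddings given by the first factors of the summands. They may run over the new sheets, and there they may meet the preimage of the branch set. To avoid this, we replace the discs in the new sheets by acyclic manifolds lying over $\Omega.$

Call a homology $k$--sphere \emph{elementary} if it bounds a framed acyclic manifold with handles of index at most two. Connected sums of elementary homology spheres are elementary. By (T3), every finitely generated perfect subgroup of the fundamental group of a space is the image of $\pi_1$ under a map from an elementary homology sphere that factors through an acyclic complex.

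\begin{lemma}[Acyclic handles]\label{lem:handles}
There is an elementary homology sphere $H$ with the following property, where $E$ is the complement of an open disc in $H.$ There are disjoint embeddings $h_i\colon E\times D^k\to\Omega,$ each surjective on $\pi_1,$ such that $h_i(\partial E\times D^k)=p(V_i)$ and $h_i$ leaves $p(V_i)$ on the negative side. Here the $V_i$ may need to be narrowed.
\end{lemma}

\begin{proof}
The coinvariants of the $G$--module $\pi_k(Y,\Omega)$ are $H_k(Y,\Omega)=0.$ Since $pa_i$ is null-homotopic in $Y,$ its class lies in $I\cdot\pi_{k-1}(\Omega),$ where $I$ is the augmentation ideal of $\Z G.$

Choose $H$ with a map to $\Omega$ that is onto $G,$ and give $H$ a cell structure with a single $k$--cell. Altering the map on the $(k-1)$--cells changes the class of $\partial E\to\Omega$ by an arbitrary coboundary. By Poincar\'e duality, $H^k(H;\pi_{k-1}(\Omega))$ is the group of coinvariants, so the coboundaries are precisely $I\cdot\pi_{k-1}(\Omega).$ Hence the core of $pa_i$ extends to a map $E\to\Omega$ that is onto $G.$

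The framing on a collar of $p(V_i)$ is the one that extends over $D^k\times D^k.$ It also extends over $E\times D^k,$ because $H$ is stably parallelisable. So (T1) gives immersions $h_i$ extending collars on the negative sides. Remove the double points of their cores by piping them across the boundaries. The interiors of the cores miss the boundary spheres by general position, and it remains to shrink the factor $D^k.$
\end{proof}

Let $Z$ be the closure in $\Omega$ of the complement of the images of the $h_i,$ and let $\wt Z=p^{-1}(Z).$ Note that $\pi_1(Z)=G.$ Let $Z_1\subset X_1$ be the union of $\wt Z$ and, for each $i,$ the copy of $h_i(E\times D^k)$ in the $i$--th new sheet. The interior of $Z_1$ lies in $O,$ and its image is disjoint from the branch set of $f_1.$

\begin{lemma}\label{lem:represent}
For each $j$ there are an elementary homology sphere $P_j$ and a map $P_j\to Z_1$ that is homotopic in $X_1$ to a map of degree one onto the core of $x_j.$ Moreover, $P_j$ is the union of copies of $E,$ mapped parallel to the cores of the acyclic handles, and a connected manifold $R_j,$ mapped to $\wt Z$ so that the image of $\pi_1(R_j)$ is $K.$
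\end{lemma}

\begin{proof}
The new sheets are simply connected. So the core of each acyclic handle is homotopic in its new sheet, relative to the boundary, to a map of degree one onto $D^k$ followed by a singular disc $e_i.$

Let $\Omega'\subset X_1$ be $\wt\Omega$ cut along the $V_i.$ The map $\Omega'\to\wt\Omega$ is $k$--connected. By Lemma~\ref{lem:kernel}, the image of $x_j$ in $\pi_k(T)$ comes from the space $\Omega'\cup\bigcup e_i$ obtained by attaching the discs to $\Omega'.$ The kernel of $\pi_k(X_1)\to\pi_k(T)$ is generated over $\Z\pi$ by the belt spheres, which are meridians of the $a_i$ and can be taken in $\Omega'.$ So $x_j$ itself comes from $\Omega'\cup\bigcup e_i.$

We claim that $(\Omega',\wt Z)$ is $k$--connected. Since $h_i$ is onto $G,$ the preimage of its core under $p$ is connected and has $d$ boundary components. Only one of these lies on a slit. A generic disc of dimension at most $k$ meets this preimage in finitely many points, and these can be piped across one of the other boundary components. This proves the claim.

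Hence $x_j$ is represented by a sphere consisting of copies of the $e_i$ and a punctured sphere in $\wt Z.$ Replace each copy of $e_i$ by the corresponding copy of $E.$ Then take the connected sum with an elementary homology sphere in $\wt Z$ that carries $K$ and factors through an acyclic complex. This summand is null-homotopic in $X_1$ by (T3).
\end{proof}

\begin{lemma}[Transitive action gives embedding]\label{lem:embed}
The maps $P_j\to Z_1$ are homotopic to the cores of embeddings $P_j\times D^k\to\operatorname{int}Z_1$ whose union is embedded by $f_1.$
\end{lemma}

\begin{proof}
Let $P_j=\partial C_j$ as in the definition of elementary. Then $C_j\times D^{k-1}$ embeds in $S^n$ by general position. So $P_j\times D^k$ embeds in $S^n,$ and we give it the induced framing. The exterior of a small meridian sphere of $P_j$ is a standard $S^k\times D^k,$ and we obtain a framed embedding $\iota_j\colon P_j\times D^k\to S^k\times D^k$ of degree one.

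By (T1), $P_j\to Z_1$ is homotopic to the core of a framed immersion $g_j\colon P_j\times D^k\to\operatorname{int}Z_1.$ Since $E$ is acyclic, we can prescribe that the copies of $E,$ for all $j,$ are mapped to disjoint parallel copies of the cores of the acyclic handles, and that $R_j$ is mapped to $\wt Z.$ The uniqueness in (T1) has two consequences.
\begin{itemize}
\item[(a)] In $X_1,$ the $g_j$ are regularly homotopic to the disjoint embeddings $x_j\iota_j.$ The image of $\pi_1(P_j)$ in $\pi$ is trivial, so the intersection and self-intersection numbers of the cores over $\Z\pi$ are defined, and they vanish.
\item[(b)] In $S^n,$ each $f_1g_j$ is framed by Lemma~\ref{lem:stable}, and so is regularly homotopic to an embedding. Its self-intersection number, which lies in $\Z$ for $k$ even and in $\Z_2$ for $k$ odd, therefore vanishes. Mutual intersection numbers in $S^n$ are also zero.
\end{itemize}

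All double points of the cores of the $f_1g_j$ are double points of $\bigsqcup R_j\to Z.$ Join each $R_j$ to a base point of $\wt Z.$ A double point with ordered branches then determines a double coset in $K\backslash G/K.$ Suppose two double points between $R_j$ and $R_l,$ where possibly $j=l,$ have the same double coset and opposite signs. Since $\pi_1(R_j)$ and $\pi_1(R_l)$ map onto $K,$ the Whitney circle can be chosen to be null-homotopic in $Z.$ As $k\ge3,$ the pair can be removed by a regular homotopy in the interior of $Z,$ and this lifts to $\wt Z.$

The double points whose cosets lie in $\pi_1(\wt Z)/K=\pi$ are exactly those that lift to double points in $\wt Z.$ They cancel in pairs by (a). All other double points have \emph{one and the same} double coset, for either order of the branches, by Proposition~\ref{pro:Y}(4). By (b), their signed count is zero for each $j$ and $l,$ except that for $j=l$ and $k$ odd we only know that their number is even. In that case, exchanging the branches reverses the sign. So these double points also cancel in pairs. Finally, shrink the factor $D^k.$
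\end{proof}

\begin{proposition}\label{pro:even}
If $n=2k,$ then $M$ is obtained from $X_1$ by slitting.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:embed}, the hypersurfaces $P_j\times D^{k-1}$ are slits with disjoint images. Let $M'$ be the result of slitting along them. The $P_j$ have codimension at least three and trivial image in $\pi,$ so $\pi_1(M')=\pi$ by van Kampen's theorem.

Glue the trace of these slits along $X_1$ to the boundary connected sum of $M\times[0,1]$ with $r$ copies of $S^k\times D^{k+1}.$ This gives a cobordism from $M$ to $M'.$ Relative to $M,$ it is simple homotopy equivalent to
$$M\vee\bigvee_{j=1}^r\big(S^k\cup\operatorname{cone}(P_j)\big),$$
where each cone is attached by a map of degree one. Each of the $r$ summands is a finite contractible complex, so the inclusion of $M$ is a simple homotopy equivalence. By duality the cobordism is an $s$--cobordism, and hence $M'$ is diffeomorphic to $M.$
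\end{proof}

\subsection{Conclusion and consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemma~\ref{lem:slit} and Propositions~\ref{pro:X}, \ref{pro:odd} and~\ref{pro:even} give a smooth branched covering $M\to S^n.$ Its branch set consists of a knotted sphere and the boundaries of orientable slits, and it is simple over the latter. Over a tubular neighbourhood $S^{n-2}\times D^2$ of the knot, there are $d$ ramified components. On each of them, compose the covering with a diffeomorphism of $D^2$ that is the identity near the boundary, choosing these so that the origin is moved to $d$ distinct points. This replaces the knot by $d$ parallel copies and makes the covering simple.
\end{proof}

Homotopy spheres are stably parallelisable by Kervaire and Milnor~\cite{KM}, and every closed hyperbolic manifold has a stably parallelisable finite covering by Sullivan~\cite{Su}. Together with the results in dimensions at most four, Theorem~\ref{thm:main} gives:

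\begin{corollary}
In every dimension $n\ge2,$ the torus, every compact connected Lie group, and some finite covering of any closed hyperbolic manifold are simple coverings of $S^n$ with smooth branch set. The same holds for every homotopy sphere of dimension $n\ge5.$
\end{corollary}

Combining the theorem with the computation of the tangent bundle that underlies \cite{Br}, we also obtain a characterisation.

\begin{corollary}
Let $M$ be a closed, connected manifold of dimension $n\ge5$ with $H^2(M;\Z)=0.$ Then $M$ is a simple smooth branched covering of $S^n$ with orientable branch set if and only if it is stably parallelisable.
\end{corollary}

\begin{proof}
Given such a covering $f,$ the normal bundle $\nu$ of its critical set is a complex line bundle. The derivative of $f$ is an isomorphism away from the critical set. Near it, the derivative is, up to homotopy, the sum of an isomorphism and the map $\nu\to\nu\otimes\nu$ given by the tautological section. So the stable class $TM-f^*TS^n$ is pulled back from the Thom space $MSO(2)\simeq\mathbb{C}P^\infty,$ and it vanishes since $H^2(M;\Z)=0.$ The converse is Theorem~\ref{thm:main}.
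\end{proof}

Our construction gives no useful control over the number of sheets.

\begin{problem}
Can the degree in Theorem~\ref{thm:main} be bounded in terms of $n$? What is the least degree of a covering $T^n\to S^n$ with smooth branch set? It is at least $n$ by \cite{BE}.
\end{problem}


\begin{thebibliography}{99}
\bibitem{Gr} M. Gromov, \emph{Manifolds: where do we come from? What are we? Where are we going?}, in: The Poincar\'e conjecture, Clay Math. Proc. 19 (2014), 81--144.
\end{thebibliography}

\end{document}
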